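\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=2.9cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[thm]{Definition}
\newtheorem{ex}[thm]{Example}

\newcommand{\zz}{\mathbb{Z}}
\newcommand{\ff}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\RZ}{\mathrm{RZ}}
\newcommand{\bRZ}{\mathbf{RZ}}
\newcommand{\Nilp}{\mathbf{Nilp}}
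\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\perf}{\mathrm{perf}}
\newcommand{\sm}{\mathrm{sm}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\length}{length}

\begin{document}

\title[Representability of Rapoport-Zink functors]{Representability of Rapoport-Zink functors for flat group schemes and arbitrary cocharacters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The theory of $G$-displays attaches a Rapoport-Zink functor to a triple $(G,\mu,b)$, where $G$ is a flat affine group scheme of finite type over $\zz_p$ and $\mu$ is any cocharacter. We determine exactly when this functor is representable. For smooth $G$ the condition is a single equality between the Hodge and Newton polygons of the adjoint isocrystal. For non-smooth $G$ there is one further condition, of Hasse invariant type. When the conditions hold, the functor is a formally smooth formal scheme, and we compute its dimension. When they fail, it is not even a sheaf. The conjecture of B\"ultel and Pappas, with its slope hypothesis removed, is a special case.
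\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix a prime $p$. Rapoport and Zink \cite{RZ} showed that the deformations of a $p$-divisible group by quasi-isogenies form a formal scheme. B\"ultel and Pappas \cite{BP} restated this moduli problem in terms of Zink's displays \cite{Zi} and extended it to a reductive group $G$ over $\zz_p$ with a minuscule cocharacter $\mu$. They conjectured that their functor is representable when $-1$ is not a slope of the adjoint isocrystal, and they proved this for data of Hodge type after restriction to Noetherian rings.

Building on Lau's higher frames \cite{La}, Daniels \cite{Da} gave a definition of the functor which makes sense for every flat affine $G$ and every $\mu$. He proved representability on all $p$-nilpotent rings for data of unramified EL-type whose standard isocrystal has no slope zero. Bartling and Hoff \cite{BH} later treated nilpotent displays for $\GL_n$ without using $p$-divisible groups. In the prismatic setting, Gardner and Madapusi \cite{GM} constructed group-theoretic analogs of the stack of $p$-divisible groups. We understand that Lee and Madapusi have announced Rapoport-Zink spaces built on these stacks for reductive $G$ and minuscule $\mu$. We know of no earlier representability result for the functor of \cite{Da} when $\mu$ is not minuscule or $G$ is not smooth. Here we settle the question for all $G$, $\mu$ and $b$.

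To state the result, let $k=\overline{\ff}_p$, $W=W(k)$ and $K=W[1/p]$. By a \emph{datum} $(G,\mu,b)$ we mean a flat affine group scheme $G$ of finite type over $\zz_p$, a cocharacter $\mu$ of $G_W$, and an element $b\in G(W)\mu^\sigma(p)$. Let $H=L^+_\mu G$ be the display group, recalled in \S\ref{sub-frame}. For a $p$-nilpotent $W$-algebra $R$ put
\[
Z(R)=\{(U,g)\in G(W(R))\times G(W(R)[1/p]) \mid g^{-1}bF(g)=U\mu^\sigma(p)\}.
\]
The group $H$ acts on $Z$ by $(U,g)\cdot h=(\tau(h)^{-1}U\sigma(h),\,g\tau(h))$. Let $\bRZ_{G,\mu,b}=[Z/H]$ be the fpqc quotient stack, and let $\RZ_{G,\mu,b}$ be its functor of isomorphism classes. The stack classifies Tannakian $(G,\mu)$-displays with a $G$-quasi-isogeny to the framing object. This is \cite[Theorem 4.7]{Da}, whose proof applies to any datum; we only use the description as a quotient.

Let $-m_1,\dots,-m_c$ be the weights of $\Ad\circ\mu$ on $\Lie(G_K)$, and let $-\lambda_1,\dots,-\lambda_c$ be the slopes of the isocrystal $(\Lie(G_K),\Ad(b)\sigma)$. With $x^+=\max(x,0)$, define
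\begin{equation}\label{eq-delta}
\delta=\sum_i(m_i-1)^+-\sum_i(\lambda_i-1)^+,\qquad d=\#\{i\mid m_i\ge1\}-\#\{i\mid\lambda_i\ge1\}.
\end{equation}
One always has $\delta\ge0$. The failure of $G$ to be smooth is measured by the representation
\[
\fn=\Lie(G_{\ff_p})/\Lie((G_{\ff_p})_\red)
\]
of $(G_{\ff_p})_\red$. Write $\fn_n$ for the part of $\fn\otimes k$ on which $\mu$ has weight $-n$, and consider the following condition, which is empty when $G$ is smooth.
\begin{itemize}
\item[$(*)$] For every algebraically closed field $\kappa\supseteq k$ and every $(U,g)\in Z(\kappa)$,
\[
\fn\otimes\kappa=(\fn_{\le0})_\kappa\oplus\Ad(U)\,\sigma(\fn_{\ge1})_\kappa .
\]
\end{itemize}

\begin{thm}\label{thm-main}
For any datum $(G,\mu,b)$ the following are equivalent.
\begin{enumerate}[\textup{(}i\textup{)}]
\item $\RZ_{G,\mu,b}$ is representable by a formal scheme.
\item $\RZ_{G,\mu,b}$ is an fpqc sheaf.
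\item The objects of $\bRZ_{G,\mu,b}$ have no nontrivial automorphisms.
\item $\delta=0$, and $(*)$ holds.
\end{enumerate}
In this case the formal scheme is locally formally of finite type and formally smooth of relative dimension $d$ over $\Spf W$. Moreover, the group smoothening $G^\sm\to G$ induces an isomorphism $\RZ_{G^\sm,\mu,b}\cong\RZ_{G,\mu,b}$.
\end{thm}

Thus for smooth $G$ and arbitrary $\mu$, the functor is representable if and only if $\delta=0$. Both outcomes occur for non-minuscule $\mu$. For instance, the split group $E_8$ has no nontrivial minuscule cocharacter, but it has a Rapoport-Zink space of relative dimension $28$. Condition $(*)$ can fail even when $\mu$ is minuscule. These examples are in \S\ref{sub-examples}.

If all $m_i\le1$, then $\delta\le 0$, so $\delta=0$. Together with the comparison in \cite[Proposition 5.1]{Da}, this gives the following.

\begin{cor}
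Let $G$ be smooth, and suppose that the weights of $\Ad\circ\mu$ are $\ge-1$. Then $\RZ_{G,\mu,b}$ is a formally smooth formal scheme, locally formally of finite type, for every $b$. In particular, \cite[Conjecture 4.2.1]{BP} holds, and its hypothesis on the slopes of $\Ad(b)$ is unnecessary.
\end{cor}

The proof does not use Grothendieck-Messing theory, which is not available in this generality. We linearize the action of $H$ instead. This gives a square matrix over the Cartier ring modulo $F$, whose kernel consists of infinitesimal automorphisms and whose cokernel is the tangent space. In \S\ref{sec-displays} we show that this matrix is injective at all geometric points exactly when (iv) holds. Its cokernel then has constant dimension $d$. Constancy allows us to control deformations along kernels of Frobenius, which need not be nilpotent. In \S\ref{sec-RZ} we identify the perfection of the functor with an affine Deligne-Lusztig variety. In \S\ref{sec-rep} we prove a representability criterion which builds a formal scheme from these two pieces of information.

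\subsection{Notation}
\begin{itemize}[leftmargin=*]
\item $\Nilp_W$ is the category of $W$-algebras in which $p$ is nilpotent. The letter $\kappa$ always denotes an algebraically closed extension of $k$.
\item $F$ and $V$ are the Frobenius and Verschiebung of $W(R)$, and $I_R=VW(R)$. The Frobenius of $\kappa$ and of $W(\kappa)$ is also written $\sigma$, as is $1\otimes\sigma$ on a tensor product.
\item For $R\in\Nilp_W$ and $r\in\zz$, let $R^{[r]}$ be the ring $R/pR$ with $k$ acting through $\sigma^r$. For $r\ge0$ the $p^r$-th power map $R\to R^{[r]}$ is a map of $W$-algebras. Its kernel is $J_r(R)$, and $R_\perf=\varinjlim R^{[r]}$.
\item We call $R$ \emph{semiperfect} if the Frobenius of $R/pR$ is surjective. Then $R/J_r(R)=R^{[r]}$. Every $R$ has a faithfully flat semiperfect extension, obtained by repeatedly adjoining $p$-th roots. So a map of presheaves which is bijective on semiperfect rings induces an isomorphism of fpqc sheaves.
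\item If $E$ is a representation over $\ff_p$ or $\zz_p$, then $E_n\subseteq E\otimes W$ is the part on which $\mu$ has weight $-n$.
\end{itemize}

\section{Preliminaries}

\subsection{The Witt frame and small ideals}\label{sub-frame}
We follow \cite{La} and \cite[\S2.1, \S3.1]{Da}. The graded $W$-algebra $W(R)^\oplus$ is $W(R)t^{-n}$ in degree $n\le0$ and $I_R$ in degree $n\ge1$. In positive degrees the product is $V(a)\cdot V(a')=V(aa')$. There are ring homomorphisms $\sigma,\tau\colon W(R)^\oplus\to W(R)$, given in degree $n$ by
\begin{equation}\label{eq-frame}
\begin{aligned}
\tau(at^{-n})&=a, & \sigma(at^{-n})&=p^{-n}F(a) && (n\le0),\\
\tau(V(a))&=p^{n-1}V(a), & \sigma(V(a))&=a && (n\ge1).
\end{aligned}
\end{equation}
The action $g\mapsto\mu(s)^{-1}g\mu(s)$ grades $\cO(G_W)$. For a graded $W$-algebra $S$, let $G(S)_\mu$ be the group of graded homomorphisms $\cO(G_W)\to S$. The display group is $H(R)=G(W(R)^\oplus)_\mu$. For $U\in G(W(R))$ and $h\in H(R)$ we write $U\cdot h=\tau(h)^{-1}U\sigma(h)$.

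\begin{Def}
An ideal $J\subseteq R$ is \emph{small} if $pa=a^p=0$ for all $a\in J$.
\end{Def}

A finitely generated small ideal is nilpotent. The quotient map by a nilpotent ideal, and the map $R\to R/J_r(R)$, are finite composites of quotients by small ideals.

If $J$ is small, then $F[a]=p[a]=0$ for $a\in J$, so $F$ and $p$ annihilate $W(J)$. Since $V(x)y=V(xF(y))$, we also have $I_RW(J)=0$. Hence $W(J)$ is a nil ideal, it is a module over $R/pR$, and
\begin{equation}\label{eq-rigid}
W(R)[1/p]=W(R/J)[1/p].
\end{equation}

A \emph{linear ideal} of $W(R)$ is an ideal $\fa=V^mW(J)$, where $J$ is small and either $m\ge1$ or $J^2=0$. Let $\fa^\oplus\subseteq W(R)^\oplus$ be $\fa t^{-n}$ in degree $n\le0$ and $V(\fa)$ in degree $n\ge1$. By the identities above, $\fa$ and $\fa^\oplus$ are ideals of square zero killed by $p$. Both $\sigma$ and $\tau$ map $\fa^\oplus$ into $\fa$.

\subsection{Matrices over the Cartier ring}
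For an $\ff_p$-algebra $R$, let $\EE_R$ be the ring of series $\sum_{i\ge0}V^ia_i$ with $a_i\in R$, subject to $aV=Va^p$. This is the Cartier ring modulo $F$. If $J$ is a small ideal of a ring $R\in\Nilp_W$, then each $V^mW(J)$ is a left $\EE_{R/pR}$-module on which $V$ is injective. For an $R$-module $J$ we also have the left $\EE_R$-module $\EE(J)=\prod_{i\ge0}V^iJ$. For a small ideal of square zero, $W(J)=\EE(J)$.

Over $\kappa$, every nonzero element of $\EE_\kappa$ is a unit times a power of $V$. So row and column operations bring any $P\in M_r(\EE_\kappa)$ to the form $\mathrm{diag}(V^{e_1},\dots,V^{e_r})$ with $0\le e_i\le\infty$, where $V^\infty=0$. The \emph{index} of $P$ is
\[
\ind(P)=\sum e_i=\dim\coker(P\colon\EE_\kappa^r\to\EE_\kappa^r).
\]
It is finite if and only if $P$ is injective, and it is additive for products. The following is a form of Weierstrass preparation.

\begin{lemma}\label{lem-weier}
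Let $R$ be an $\ff_p$-algebra. Suppose that $P\in M_r(\EE_R)$ has the same finite index $d$ at all geometric points of $\Spec R$.
\begin{enumerate}[\textup{(}a\textup{)}]
\item There are $N\ge1$ and $S\in M_r(\EE_R)$ such that $PS=V^N$, and such that $P$ is injective on $(V^N\fa)^r$ for every left $\EE_R$-module $\fa$ on which $V$ is injective.
\item There is a projective $R$-module $Q$ of rank $d$, compatible with base change, together with exact sequences
\[
0\to\EE(J)^r\xrightarrow{P}\EE(J)^r\to Q\otimes_RJ\to0
\]
which are functorial in the $R$-module $J$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $Q_j$ be the cokernel of $P$ on $(\EE_R/V^j\EE_R)^r$. It is a finitely presented right $R$-module, and its formation commutes with base change. For $j\ge d$ its fibers have dimension $d$. Over $R_\red$, the surjection $Q_{d+1}\to Q_d$ is therefore an isomorphism of projective modules. Hence there is a matrix $S_0$ with
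\[
PS_0=V^d+\sum_{i\le d}V^iC_i+V^{d+1}C,
\]
where the $C_i\in M_r(R)$ have nilpotent entries. For large $m$ we have $C_iV^m=0$, so $PS_0V^m=V^{d+m}(1+VC')$ for some $C'$. Since $1+VC'$ is invertible, we obtain $PS=V^N$ for some $S$ and $N$.

The matrix $S$ has constant index $rN-d$, so the same argument gives $SS'=V^{N'}$. Then $S'$ is injective on $\fa^r$, and so is $PV^{N'}=V^NS'$. It remains to replace $N$ by $\max(N,N',1)$.

(b) The matrix $PV^N$ is injective on every $\EE(J)^r$. Its image contains $V^{2N}\EE(J)^r$, because $PSV^N=V^{2N}$ and $SV^N\in V^NM_r(\EE_R)$. Its cokernel is therefore $Q'\otimes J$ for a finitely presented module $Q'$. By the snake lemma this is exact in $J$, so $Q'$ is projective. Now $P$ induces a map of finite projective modules $(\EE_R/V^N\EE_R)^r\to Q'$. After tensoring with $J$, this map has the same kernel and cokernel as $P$ on $\EE(J)^r$. It is injective at geometric points, so it is split injective. Let $Q$ be its cokernel.
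\end{proof}

\subsection{Flat group schemes}\label{sub-flat}
By \cite[Proposition 1.3]{PR} there is a closed embedding of $G$ in a general linear group $\Gamma$ over $\zz_p$ such that $B=\Gamma/G$ is a quasi-affine scheme. Since $\Gamma\to B$ is faithfully flat, $B$ is smooth. Let $o\in B(\zz_p)$ be the base point, and put
\[
\fg=\Lie(G_{\ff_p}),\qquad T=\coker(\Lie\Gamma\to T_oB).
\]
The generic fiber of $G$ is smooth, so $T$ is finite. The kernel of $\Lie\Gamma\to T_oB$ is the lattice $\Lie(G)$, and the kernel modulo $p$ is $\fg$. So we have an exact sequence of representations
\begin{equation}\label{eq-lie}
0\to\Lie(G)/p\to\fg\to T[p]\to0.
\end{equation}
If $G$ is smooth then $T=0$, and the rest of this subsection is not needed.

By the structure theorem of Dieudonn\'e and Cartier \cite[VII$_B$, \S5]{SGA3}, the completed local ring of $G_{\ff_p}$ at the identity has the form
\begin{equation}\label{eq-structure}
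\ff_p[[x_1,\dots,x_a,z_1,\dots,z_c]]/(x_1^{q_1},\dots,x_a^{q_a}),
\end{equation}
where the $q_j>1$ are powers of $p$. The $x_j$ give a basis of $\fn^\vee$. We write $E^{(p^i)}$ for the pullback of a representation $E$ along the $i$-th power of Frobenius.

\begin{lemma}\label{lem-twist}
The representations $T/pT$ and $\fn$ of $(G_{\ff_p})_\red$ have finite filtrations, with graded pieces indexed by $i\ge1$, such that $\mathrm{gr}_i(T/pT)\cong(\mathrm{gr}_i\,\fn)^{(p^i)}$.
\end{lemma}

\begin{proof}
The completed local ring of $\Gamma_{\ff_p}$ at the identity can be written as $\ff_p[[x,z,y]]$, in such a way that the ideal of $G_{\ff_p}$ is $\fc=(y,x_j^{q_j})$. Let $\fm$ be its maximal ideal. By flatness of $\Gamma\to B$, the cotangent space of $B_{\ff_p}$ at $o$ is $\fc/\fm\fc$. So $(T/pT)^\vee=\ker(\fc/\fm\fc\to\fm/\fm^2)$, and the $x_j^{q_j}$ form a basis of it.

For $i\ge1$ consider the elements $f\in\fm$ with $f^{p^i}\in\fc$. Their images in $\fg^\vee$ form the span of the $x_j$ with $q_j\le p^i$. The classes of their $p^i$-th powers form the span of the $x_j^{q_j}$ with $q_j\ge p^i$. These descriptions remain valid over $k$ and do not involve coordinates, so they give filtrations stable under conjugation. The map $f\mapsto f^{p^i}$ induces an equivariant $\sigma^i$-linear bijection between the $i$-th graded pieces, sending $x_j$ to $x_j^{q_j}$. Now dualize.
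\end{proof}

Put $G_0=G$, and let $G_{i+1}$ be the dilatation of $G_i$ along its reduced special fiber \cite[\S3.2]{BLR}. Thus $\cO(G_{i+1})=\cO(G_i)[\mathfrak J/p]$, where $\mathfrak J$ is the radical of $p\cO(G_i)$. These are flat affine group schemes of finite type with the same generic fiber. Write $\fg(G_i)$ and $\fn(G_i)$ for the corresponding representations. Let $G^\sm\to G$ be the group smoothening \cite[\S7.1, Theorem 5]{BLR}. It is a smooth affine model of the generic fiber, and every map from a smooth $\zz_p$-scheme to $G$ factors uniquely through it.

\begin{lemma}\label{lem-dilate}
\begin{enumerate}[\textup{(}a\textup{)}]
\item If $\Lambda$ is a $p$-torsion free $\zz_p$-algebra and $\Lambda/p$ is reduced, then $G_i(\Lambda)=G(\Lambda)$.
\item The kernel of $\fg(G_{i+1})\to\fg(G_i)$ embeds equivariantly in $\fn(G_i)$.
\item For large $i$ we have $G_i=G^\sm$.
\end{enumerate}
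\end{lemma}

\begin{proof}
Part (a) is the universal property of dilatations.

For (b), let $I$ be the augmentation ideal of $G_i$ and let $\mathfrak J_0=\mathfrak J\cap I$. The map $f\mapsto d(f/p)$ is an equivariant surjection from $\mathfrak J_0$ onto the cokernel of $\fg(G_i)^\vee\to\fg(G_{i+1})^\vee$. It kills $pI+I\mathfrak J_0$. By \eqref{eq-structure} we have $\mathfrak J_0/(pI+I\mathfrak J_0)=\fn(G_i)^\vee$.

For (c) we adapt N\'eron's argument \cite[\S3.3]{BLR}. By (a), $G^\sm$ maps to every $G_i$. So the decreasing sequence of lattices $\Lie(G_i)$ is eventually constant. Take $i$ in this range. The map $\fg(G_{i+2})\to\fg(G_i)$ has rank at least $c$, by \eqref{eq-lie}. It factors through the differential of $(G_{i+1,\ff_p})_\red\to(G_{i,\ff_p})_\red$. Both of these groups are smooth of dimension $c$, so the map between them is \'etale.

Write \eqref{eq-structure} for $G_i$, and suppose that $a>0$. By flatness the completed local ring of $G_i$ is
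\[
\zz_p[[x,z]]/(\Phi_1,\dots,\Phi_a),\qquad\Phi_j=x_j^{q_j}+pf_j(x,z),
\]
with the identity section given by $x=z=0$. The completed local ring of $G_{i+1}$ is a $p$-torsion free quotient of $\zz_p[[x',z]]$, where $x=px'$. The series $\Phi_j(px',z)/p$ vanishes in it, and is congruent to $f_j(0,z)$ modulo $p$. By the \'etaleness just shown, $f_j(0,z)\equiv0$ modulo $p$. Hence the series $\Phi_j(px',z)/p^2$ are integral, and they are relations for $G_{i+1}$.

The cotangent module of $G_i$ along the identity has rank $c$. The length of its torsion is the least valuation of a maximal minor of the Jacobian of the $\Phi_j$ at the origin. For the new relations, each such minor is divided by at least $p^a$. The cotangent module of $G_{i+1}$ is a quotient, still of rank $c$, of the module presented by the new Jacobian. So the length of the torsion drops strictly. It follows that some $G_i$ is smooth, and then $G_i=G^\sm$ by the universal properties.
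\end{proof}

In particular $\mu$ lifts to each $G_i$, and $G^\sm(W(\kappa))=G(W(\kappa))$. So $(G_i,\mu,b)$ and $(G^\sm,\mu,b)$ are data with the same $\delta$, $d$ and $Z(\kappa)$ as $(G,\mu,b)$.

\section{Deformations of $G$-displays}\label{sec-displays}

\subsection{The linearized action}
Let $E$ be a representation of $G_{\ff_p}$ of dimension $r$, and let $U\in G(W(R))$. For a linear ideal $\fa$ put $E[\fa]=\bigoplus_nE_n\otimes_k\fa^\oplus_n$, a subgroup of $E\otimes_{\ff_p}\fa^\oplus$. Define
\[
P_{E,U}=\tau-U\sigma\colon E[\fa]\to E\otimes_{\ff_p}\fa.
\]
For $n\le0$ we identify $E_n\otimes_k\fa_n^\oplus$ with $E_n\otimes_k\fa$. For $n\ge1$ we identify it with $\sigma(E_n)\otimes_k\fa$ by means of $V=1\otimes V$, which satisfies $V(\sigma(v)\otimes a)=v\otimes V(a)$. Since $p$ and $F$ kill $\fa$, formula \eqref{eq-frame} gives
\begin{equation}\label{eq-P}
P_{E,U}(x,y)=x+V(y_1)-Uy,\qquad x\in E_{\le0}\otimes_k\fa,\quad y=\sum_{n\ge1}y_n\in\sigma(E_{\ge1})\otimes_k\fa.
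\end{equation}
After a choice of bases, this formula defines a matrix in $M_r(\EE_{R/pR})$, which we also call $P_{E,U}$. It depends only on the image of $U$ in $G(R/pR)$. We abbreviate $P_U=P_{\fg,U}$.

The elements of $H(R)$ which are trivial modulo $\fa^\oplus$ are the $1+\xi$ with $\xi\in\fg[\fa]$. The elements of $G(W(R))$ which are trivial modulo $\fa$ are the $1+e$ with $e\in\fg\otimes\fa$. In this notation
\begin{equation}\label{eq-linear}
((1+e)U)\cdot(1+\xi)=(1+e-P_U\xi)\,U.
\end{equation}

Now let $U\in G(W(\kappa))=G^\sm(W(\kappa))$. For a representation $E$ of $G^\sm_{\ff_p}$, and in particular for one of $(G_{\ff_p})_\red$, put $\ind_U(E)=\ind(P_{E,U})$. We record three properties.
\begin{enumerate}[(I1)]
\item $\ind_U$ is additive in short exact sequences. This follows from the snake lemma, since injectivity passes to subrepresentations and finiteness of the cokernel passes to quotients.
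\item $\ind_U(E)=0$ if and only if $E_\kappa=(E_{\le0})_\kappa\oplus U\sigma(E_{\ge1})_\kappa$. To see this, reduce \eqref{eq-P} modulo $V$.
\item For $i\ge1$, $\ind_U(E^{(p^i)})$ is $0$ if $\ind_U(E)=0$, and is infinite otherwise. Indeed, the weights of $E^{(p^i)}$ are divisible by $p$, so its matrix does not involve $V$ and has index $0$ or $\infty$. The condition in (I2) for $E^{(p^i)}$ is obtained from that for $E$ by applying $\sigma^i$.
\end{enumerate}

\subsection{The index and the Newton polygon}
For a representation which lifts to characteristic zero, the index depends only on the isogeny class. The next proposition is close in spirit to Katz's Hodge-Newton decomposition \cite{Ka}. The lattices in its proof are those of Willis's theory of tidy subgroups \cite{Wi}.

\begin{prop}\label{prop-index}
Let $L$ be a representation of $G$ on a free $\zz_p$-module of rank $r$, and let $U\in G(W(\kappa))$. Let $-m_i$ be the weights of $\mu$ on $L$, and let $-\lambda_i$ be the slopes of $U\mu^\sigma(p)\sigma$ on $L\otimes W(\kappa)[1/p]$. Define $\delta_L$ and $d_L$ by \eqref{eq-delta}. Then $\delta_L\ge0$, and
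\[
\ind_U(L/p)=\begin{cases}d_L&\text{if }\delta_L=0,\\ \infty&\text{if }\delta_L>0.\end{cases}
\]
\end{prop}

\begin{proof}
Let $M=L\otimes W(\kappa)=\bigoplus M_n$ and $\psi=pU\mu^\sigma(p)\sigma$. Then $\psi=p^{1-n}U\sigma$ on $M_n$, and the slopes of $\psi$ are the $1-\lambda_i$. Put
\[
M^{(j)}=\{x\in M\mid\psi x,\dots,\psi^jx\in M\},\qquad\ell_j=\length(M/M^{(j)}).
\]
We have $M^{(1)}=\bigoplus p^{(n-1)^+}M_n$, so $\ell_1=\sum(m_i-1)^+$.

We claim that $\ell_j=j\sum(\lambda_i-1)^++O(1)$. Replacing $M$ by another lattice changes $\ell_j$ by a bounded amount. Take the sum of a $\psi$-stable lattice in the part of slopes $\ge0$ and a $\psi^{-1}$-stable lattice in the part of slopes $<0$. For this lattice the formula holds without error term, and the claim follows.

Consider the maps
\[
\theta_j\colon(M^{(1)})^j\to M^{j-1},\qquad(x_1,\dots,x_j)\mapsto(x_2-\psi x_1,\dots,x_j-\psi x_{j-1}).
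\]
They are linear once we twist the scalars on the factors by suitable powers of $\sigma$. Projection to $x_1$ identifies $\ker\theta_j$ with $M^{(j)}$. The map $x\mapsto(x_1,\theta_jx)$ from $(M^{(1)})^j$ to $M^j$ is unipotent after inverting $p$, so its cokernel has length $j\ell_1$. Hence
\[
\length(\coker\theta_j)=j\ell_1-\ell_j=j\delta_L+O(1).
\]
In particular $\delta_L\ge0$. Let $e_j$ be the dimension of the cokernel of $\theta_j$ modulo $p$. The sum of $a$ copies of $\theta_j$ is $\theta_{aj}$ followed by a projection, so $e_{aj}\ge ae_j$. Consequently all $e_j$ vanish if $\delta_L=0$, and the $e_j$ are unbounded if $\delta_L>0$.

Identify $M/p$ with $M^{(1)}/p$ by $z\mapsto\sum p^{(n-1)^+}z_n$. The inclusion $M^{(1)}\to M$ and the map $\psi\colon M^{(1)}\to M$ then reduce to
\[
\alpha(z)=z_{\le1}\qquad\text{and}\qquad\beta(z)=U\sigma(z_{\ge1}).
\]
Given a sequence $z^0,z^1,\dots$ in $M/p$, substitute $x=\sum_az^a_{\le0}\otimes V^{a+1}$ and $y=\sum_a\sigma(z^a_{\ge1})\otimes V^a$ in \eqref{eq-P}, with $\EE_\kappa$ in place of $\fa$. We obtain the map
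\[
P'\colon(z^0,z^1,\dots)\mapsto(-\beta z^0,\ \alpha z^0-\beta z^1,\ \alpha z^1-\beta z^2,\ \dots).
\]
It is the restriction of $P_{L/p,U}$ to the pairs $(x,y)$ with $x$ divisible by $V$. Therefore
\begin{equation}\label{eq-Pprime}
\ind(P')=\ind_U(L/p)+\#\{i\mid m_i\le0\}.
\end{equation}
With $x_a=z^{j-a}$, the truncation of $P'$ modulo $V^j$ is the reduction modulo $p$ of $x\mapsto(-\psi x_j,\theta_jx)$, up to the order of the components. Its cokernel has dimension between $e_j$ and $e_j+r$. So $\ind(P')$ is finite if and only if $\delta_L=0$.

Suppose now that $\delta_L=0$. Then $\theta_j$ is surjective, so the cokernel of the truncation is $M/(pM+\psi^jM^{(j)})$. The lattices $\psi^jM^{(j)}$ decrease, and their intersection is
\[
M^-=\{x\mid\psi^{-j}x\in M\text{ for all }j\ge0\}.
\]
Since $W(\kappa)$ is complete, $pM+\psi^jM^{(j)}=pM+M^-$ for large $j$. The module $M^-$ is a lattice in the part of slopes $\le0$, so its rank is $\#\{i\mid\lambda_i\ge1\}$.

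Finally, $M^-/p\to M/p$ is injective. Indeed, let $x\in M^-\cap pM$. The classes of the elements $\psi^{-a-1}x\in M^{(1)}$, for $a\ge 0$, form a sequence in the kernel of $P'$. As $P'$ is injective, these elements lie in $pM^{(1)}$, so $x\in pM^-$. Thus $\ind(P')=r-\#\{i\mid\lambda_i\ge1\}$, and \eqref{eq-Pprime} gives $\ind_U(L/p)=d_L$.
\end{proof}

\begin{cor}\label{cor-index}
Let $(U,g)\in Z(\kappa)$. Then $\ind_U(\fg)$ is finite if and only if $\delta=0$ and $\ind_U(\fn)=0$. In that case $\ind_U(\fg)=d$ and $\ind_U(T/pT)=0$.
\end{cor}

\begin{proof}
Since $T$ is finite, $T[p]$ and $T/pT$ have the same Jordan-H\"older factors. So \eqref{eq-lie} and (I1) give
\[
\ind_U(\fg)=\ind_U(\Lie(G)/p)+\ind_U(T/pT).
\]
Proposition \ref{prop-index} computes the first term, because $U\mu^\sigma(p)$ is $\sigma$-conjugate to $b$. By Lemma \ref{lem-twist}, (I1) and (I3), the second term is $0$ if $\ind_U(\fn)=0$ and is infinite otherwise.
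\end{proof}

By (I2), condition $(*)$ says that $\ind_U(\fn)=0$ for all $\kappa$ and all $(U,g)\in Z(\kappa)$.

\subsection{Lifting isomorphisms}
Call $U\in G(W(R))$ \emph{regular} if $\ind_U(\fg)=d$ and $\ind_U(T/pT)=0$ at all geometric points of $\Spec R$. Then Lemma \ref{lem-weier} applies to $P_U$, and we denote the resulting projective $R/pR$-module by $Q_U$. The matrix $P_{T/pT,U}$ is invertible, since it is invertible modulo $V$.

Let $H_\Gamma$ be the display group of $(\Gamma,\mu)$. For small $J$ the map $H_\Gamma(R)\to H_\Gamma(R/J)$ is surjective: lift the matrix entries in a basis which diagonalizes $\mu$. If $G$ is not smooth, the analogous statement for $H$ can fail. The following lemma is a substitute.

\begin{lemma}\label{lem-obstruction}
Let $\fa$ be a linear ideal, and let $U,U'\in G(W(R))$ with $U$ regular. Suppose that $h\in H_\Gamma(R)$ lies in $G$ modulo $\fa^\oplus$, and that $U\cdot h\equiv U'$ modulo $\fa$. Then $h$ is congruent modulo $\fa^\oplus$ to an element of $H(R)$.
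\end{lemma}

\begin{proof}
The point $ho\in B(W(R)^\oplus)$ is congruent to $o$ modulo $\fa^\oplus$, and it is equivariant for $\mathbb G_m$. So it is given by an element $\eta\in(T_oB/p)[\fa]$. Write $\tau(h)U'=(1+e)U\sigma(h)$ with $e\in\Lie\Gamma\otimes\fa$. Apply both sides to $o$, which is fixed by $U$ and $U'$. We get $\tau(\eta)=eo+U\sigma(\eta)$.

Thus the image of $\eta$ in $(T/pT)[\fa]$ is killed by $P_{T/pT,U}$, and so it is zero. Hence $\eta$ is the image of some $\xi\in(\Lie\Gamma/p)[\fa]$. The element $(1-\xi)h$ fixes $o$, so it lies in $H(R)$.
\end{proof}

\begin{prop}\label{prop-lift}
Let $J\subseteq R$ be small, and let $U,U'\in G(W(R))$ with $U$ regular. Suppose that $\bar h\in H(R/J)$ satisfies $U\cdot\bar h=U'$ over $R/J$.
\begin{enumerate}[\textup{(}a\textup{)}]
\item At most one lift $h\in H(R)$ of $\bar h$ satisfies $U\cdot h=U'$.
\item If $J^2=0$, then $\bar h$ lifts to $H(R)$.
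\item There are a finitely generated ideal $J'\subseteq J$ and a lift $h\in H(R/J')$ of $\bar h$ such that $U\cdot h=U'$ over $R/J'$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $N$ be as in Lemma \ref{lem-weier}(a) for $P_U$.

(a) We must show that $h=1$ if $h$ fixes $U$ and is trivial modulo $J$. If $J^2=0$, this follows from \eqref{eq-linear} and Lemma \ref{lem-weier}(b). The case of nilpotent $J$ follows by induction. In general, evaluate $h$ on finitely many homogeneous generators of the augmentation ideal. Let $J'\subseteq J$ be generated by the first $N+1$ Witt components of the values. Over $R/J'$ we have $h=1+\xi$ with $\xi\in\fg[V^NW(J/J')]$ and $P_U\xi=0$. So $\xi=0$ by Lemma \ref{lem-weier}(a). Thus $h$ is trivial modulo the nilpotent ideal $J'$, and $h=1$.

(b) Lift $\bar h$ to $H_\Gamma(R)$, and apply Lemma \ref{lem-obstruction} with $\fa=W(J)$.

(c) Lift $\bar h$ to $h\in H_\Gamma(R)$. Consider the values of $h$ on finitely many homogeneous generators of the ideal of $G_W$ in $\Gamma_W$, together with the entries of the matrix $U\cdot h-U'$. Let $J'\subseteq J$ be generated by their first $N+2$ Witt components, and replace $R$ by $R/J'$. Then Lemma \ref{lem-obstruction} applies with $\fa=V^{N+1}W(J)$. So we may assume that $h\in H(R)$, and that $\tau(h)U'=(1+e)U\sigma(h)$ with $e\in\fg\otimes V^{N+1}W(J)$. Since $P_US=V^N$, there is $\xi\in\fg[VW(J)]$ with $P_U\xi=-e$. By \eqref{eq-linear} we have $U\cdot((1+\xi)h)=U'$.
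\end{proof}

\section{RZ spaces}\label{sec-RZ}

Let $\cP(R)=Z(R)/H(R)$. This is the set of isomorphism classes of those objects of $\bRZ_{G,\mu,b}(R)$ whose underlying $H$-torsor is trivial.

\subsection{The perfection}
For a $p$-torsion free $W$-algebra $\Lambda$ with a $\sigma$-linear automorphism $F$, put
\begin{align*}
Z_\Lambda&=\{g\in G(\Lambda[1/p])\mid g^{-1}bF(g)\in G(\Lambda)\mu^\sigma(p)\},\\
H_\Lambda&=G(\Lambda)\cap\mu(p)^{-1}G(\Lambda)\mu(p).
\end{align*}

\begin{prop}\label{prop-perf}
Let $R\in\Nilp_W$ and $\Lambda=\varinjlim W(R^{[r]})$.
\begin{enumerate}[\textup{(}a\textup{)}]
\item We have $\varinjlim Z(R^{[r]})=Z_\Lambda$, and $\tau$ identifies $\varinjlim H(R^{[r]})$ with $H_\Lambda$. Neither set changes if $G$ is replaced by $G^\sm$.
\item The map $\varinjlim\cP(R^{[r]})\to\cP(R_\perf)$ is bijective.
\end{enumerate}
\end{prop}

\begin{proof}
The transition maps are given by $F$, and $FV=VF=p$ in characteristic $p$. So $\Lambda$ is $p$-torsion free and $\Lambda/p^n=W_n(R_\perf)$. Moreover $\tau$ identifies the degree $n$ part of $\varinjlim W(R^{[r]})^\oplus$ with $p^{n^+}\Lambda$. Since $G$ is of finite presentation, the first assertion of (a) follows. The second follows from Lemma \ref{lem-dilate}.

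The $p$-adic completion of $\Lambda$ is $\hat\Lambda=W(R_\perf)$. By (a), applied to $R$ and to $R_\perf$, the map in (b) is $Z_\Lambda/H_\Lambda\to Z_{\hat\Lambda}/H_{\hat\Lambda}$. An element of $\Lambda[1/p]$ lies in $\Lambda$ as soon as its image lies in $\hat\Lambda$. So $Z_\Lambda$ and $H_\Lambda$ are the preimages of $Z_{\hat\Lambda}$ and $H_{\hat\Lambda}$ in $G(\Lambda[1/p])$. This gives injectivity.

Each $W(R^{[r]})$ is $p$-adically complete \cite[Proposition 3]{Zi}, so the pair $(\Lambda,p\Lambda)$ is henselian. For such a pair, the $\Lambda[1/p]$-points of a smooth affine $\Lambda[1/p]$-scheme are dense in its $\hat\Lambda[1/p]$-points \cite[Proposition 5.4.21]{GR}. Since $H_{\hat\Lambda}$ is an open subgroup of $G(\hat\Lambda[1/p])$, each of its cosets meets the image of $G(\Lambda[1/p])$. This gives surjectivity.
\end{proof}

\begin{prop}\label{prop-adlv}
Let $G$ be smooth. The restriction of $\bRZ_{G,\mu,b}$ to perfect $k$-algebras is represented by a scheme which is locally the perfection of a $k$-scheme of finite type.
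\end{prop}

\begin{proof}
We work with fpqc sheaves on perfect $k$-algebras. The Witt vector affine Grassmannian $\Gr_\Gamma=L\Gamma/L^+\Gamma$ is an increasing union of perfections of projective schemes \cite{BS}. Since $G$ is smooth and $\Gamma/G$ is quasi-affine, $\Gr_G\to\Gr_\Gamma$ is a locally closed immersion \cite[Proposition 1.20]{Zh}. The $L^+G$-orbit of $\mu^\sigma(p)$ in $\Gr_G$ is locally closed. Hence so is the affine Deligne-Lusztig variety $X^G_\mu(b)\subseteq\Gr_G$, defined by the condition that $g^{-1}bF(g)$ lies locally in $L^+G\,\mu^\sigma(p)\,L^+G$. It follows that $X^G_\mu(b)$ is locally closed in $X^\Gamma_\mu(b)$. The latter is a scheme, locally perfectly of finite type, by \cite[Lemma 1.1]{HV1}; see also \cite{HV2}.

It remains to see that the map $\cP\to X^G_\mu(b)$, $(U,g)\mapsto g$, is injective and locally surjective. Note that $H(R)=H_{W(R)}$ acts freely on $Z(R)=Z_{W(R)}$ for perfect $R$. If $g$ and $gh$ both lie in $Z_{W(R)}$, with $h\in G(W(R))$, then $\mu^\sigma(p)F(h)\mu^\sigma(p)^{-1}$ is integral, so $h\in H_{W(R)}$. If $g^{-1}bF(g)=U_1\mu^\sigma(p)U_2$ with $U_1,U_2\in G(W(R))$, then $gF^{-1}(U_2)^{-1}\in Z_{W(R)}$.
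\end{proof}

\begin{lemma}\label{lem-rigid}
Let $C$ be a perfect local $k$-algebra with residue field $k$. If $(U,g_1)$ and $(U,g_2)$ in $Z(C)$ agree over $k$, then they are equal.
\end{lemma}

\begin{proof}
The matrix $\gamma=g_2g_1^{-1}$ is fixed by $\varphi=\Ad(b)F$. By the Dieudonn\'e-Manin theorem, the matrix algebra $\Lie\Gamma\otimes K$ has a basis $(v_j)$ with $\varphi^av_j=p^{c_j}v_j$, for some $a\ge1$ and $c_j\in\zz$. The coordinates $\gamma_j\in W(C)[1/p]$ of $\gamma$ satisfy $\gamma_j=p^{c_j}F^a(\gamma_j)$. Since $F$ preserves the $p$-adic order, $\gamma_j=0$ if $c_j\ne0$. If $c_j=0$, then $\gamma_j\in W(\ff_{p^a})[1/p]$, because $C$ is local. So $\gamma$ has entries in $K$, and it equals its specialization $1$.
\end{proof}

\subsection{Infinitesimal structure}

\begin{prop}\label{prop-inf}
Suppose that $\delta=0$ and that $(*)$ holds. Let $R\in\Nilp_W$, and let $J\subseteq R$ be small.
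\begin{enumerate}[\textup{(}a\textup{)}]
\item $H(R)$ acts freely on $Z(R)$.
\item Let $J^2=0$ and $(U,g)\in Z(R)$. Then $e\mapsto((1+e)U,g)$ induces a bijection from $Q_U\otimes J$ onto the fiber of $\cP(R)\to\cP(R/J)$ through $(U,g)$.
\item The map $\varinjlim\cP(R/J')\to\cP(R/J)$ is injective, where $J'$ runs through the finitely generated ideals contained in $J$.
\item If $G$ is smooth, then $\cP(R)\to\cP(R/J)$ is surjective.
\end{enumerate}
\end{prop}

\begin{proof}
By Corollary \ref{cor-index}, $U$ is regular for every $(U,g)\in Z(R)$. By \eqref{eq-rigid}, lifting a pair $(U,g)$ from $R/J$ to $R$ is the same as lifting $U$. Likewise, an identity between second components may be checked over $R/J$.

(a) If $h$ fixes $(U,g)$, then $\tau(h)=1$ in $G(W(R)[1/p])$. By Proposition \ref{prop-perf}(a), $h$ is trivial over some $R^{[r]}$, hence over its subring $R/J_r(R)$. Now apply Proposition \ref{prop-lift}(a) finitely many times.

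(b) By Proposition \ref{prop-lift}(b), every element of the fiber is represented by a pair $((1+e)U,g)$ with $e\in\fg\otimes W(J)$. If $h$ relates two such pairs, then $h$ is trivial modulo $J$, by (a) for $R/J$. The claim follows from \eqref{eq-linear} and Lemma \ref{lem-weier}(b).

Part (c) follows from Proposition \ref{prop-lift}(c), applied to the rings $R/J'$. Part (d) holds because $W(J)$ is a nil ideal.
\end{proof}

To pass from $\cP$ to the stack we need the following standard fact, for which we include a proof.

\begin{lemma}\label{lem-etale}
If $G$ is smooth, then every fpqc $H$-torsor over $R\in\Nilp_W$ is \'etale locally trivial.
\end{lemma}

\begin{proof}
Let $\fb$ be a graded ideal of square zero in a graded $W$-algebra $S$. Then $G(S)_\mu\to G(S/\fb)_\mu$ is surjective: choose any lift by smoothness, and take its degree-preserving component. The kernel is $\bigoplus_n\Lie(G)_n\otimes_W\fb_n$.

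We apply this, functorially in a flat $R$-algebra $R'$, to two families of surjections. The first consists of the maps $W(R'/p^{i+1})^\oplus\to W(R'/p^i)^\oplus$ for $i\ge1$. For the second, put $\bar R=R'/p$. Let $S_i$ be the quotient of $W(\bar R)^\oplus$ by the ideal which is $V^iW(\bar R)t^{-n}$ in degrees $n\le0$ and $V^{i+1}W(\bar R)$ in positive degrees. The second family consists of the maps $S_{i+1}\to S_i$ for $i\ge1$, and we have $H(\bar R)=\varprojlim G(S_i)_\mu$.

In each case the kernel on the level of groups is, as an abelian sheaf, a product of quasi-coherent sheaves. So it has no \v Cech $H^1$ for faithfully flat covers of affine schemes. Lifting sections step by step, we see that an $H$-torsor is trivial once the induced torsor over $R/p$ under the group $\bar R\mapsto G(S_1)_\mu$ is trivial.

Now $S_1=\bar R[t]\times_{\bar R^{[1]}}\bar R^{[1]}[u]$ with $\deg u=1$. Therefore this group is $P^+\times_{C^{(p)}}(P^-)^{(p)}$, where $C$ is the centralizer of $\mu$ in $G_k$, and $P^\pm$ are the subgroups on which conjugation by $\mu^{\pm1}$ has a limit at $0$. It is smooth by \cite[Proposition 2.1.8]{CGP}, so its torsors are \'etale locally trivial.
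\end{proof}

\section{Representability}\label{sec-rep}

\subsection{A representability criterion}

\begin{thm}\label{thm-criterion}
Let $Y$ be an fpqc sheaf of sets on $\Nilp_W$ with the following properties.
\begin{enumerate}[\textup{(R}1\textup{)}]
\item To each $y\in Y(R)$ is attached a projective $R/pR$-module $\cT_y$ of rank $d$, compatibly with base change. If $J^2=pJ=0$, then the fiber of $Y(R)\to Y(R/J)$ over $y$ is a non-empty torsor under $\cT_y\otimes J$, functorially in $(R,J)$.
\item If $J$ is small, then $Y(R/J)=\varinjlim Y(R/J')$, over the finitely generated ideals $J'\subseteq J$.
\item $Y(R_\perf)=\varinjlim Y(R^{[r]})$.
\item On perfect $k$-algebras, $Y$ is represented by a scheme $X$ which is locally the perfection of a $k$-scheme of finite type.
\item Let $C$ be a complete Noetherian local $k$-algebra with residue field $k$. If two elements of $Y(C)$ agree modulo all powers of the maximal ideal, then they agree in $Y(C_\perf)$.
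\end{enumerate}
Then $Y$ is a formal scheme, locally formally of finite type and formally smooth of relative dimension $d$ over $\Spf W$.
\end{thm}

\begin{proof}
A point of $Y(R)$ gives a continuous map $\Spec R\to X$. So open subsets of $X$ define open subfunctors of $Y$, and these satisfy the same hypotheses. We may therefore fix a closed point $x\in X$ and shrink $X$ around it at will.

\emph{Step 1: unique lifting.} Let $R_0$ be $W$ or an object of $\Nilp_W$. Let $M$ be the formal completion of a smooth affine $R_0$-scheme along a finitely generated ideal containing $p$, and let $M\to Y$ be a morphism of functors on $p$-nilpotent $R_0$-algebras. Evaluating on split square-zero extensions gives a linear map $\cT_M\to\cT_Y$ at each point of $M$. This map is compatible with the torsor structures in (R1), by functoriality and the identity $R\times_{R/J}R=R\oplus J$. Suppose that it is bijective at all geometric points, and hence at all points. Then
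\begin{equation}\label{eq-cart}
M(R)=M(R/J)\times_{Y(R/J)}Y(R)
\end{equation}
whenever $J^2=pJ=0$, and so for all nilpotent $J$. Both $M$ and $Y$ satisfy (R2). Passing to the colimit, we get \eqref{eq-cart} for small $J$, and hence for $J=J_r(R)$.

For example, let $R_0$ be a $k$-algebra, and let $y\in Y(R_0)$ have free tangent module. By (R1) we can extend $y$ to a morphism $\Spf R_0[[t_1,\dots,t_d]]\to Y$ with bijective tangent map, and \eqref{eq-cart} applies to it. In particular the deformations of $x$ to Artinian local $k$-algebras are pro-represented by $\cO=k[[t_1,\dots,t_d]]$.

\emph{Step 2: Frobenius is finite.} On $k$-algebras put $Y^{[r]}(R)=Y(R^{[r]})$. We claim that $Y_k\to Y^{[r]}$ is representable by finite morphisms. Let $z\in Y^{[r]}(R_0)$. By fpqc descent of finite schemes we may assume that $R_0$ is semiperfect. By (R1) and (R2), $z$ then lifts to some $y\in Y(R_0)$, and we may assume that $\cT_y$ is free. Extend $y$ as in Step 1. We obtain a map of sheaves
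\[
\Spec R_0[t_1,\dots,t_d]/(t_1^{p^r},\dots,t_d^{p^r})\to Y_k\times_{Y^{[r]}}\Spec R_0.
\]
By \eqref{eq-cart} for $J=J_r(R)$, it is bijective on semiperfect $R_0$-algebras $R$. So it is an isomorphism.

\emph{Step 3: an unramified model of $X$.} We may assume that $X=\Spec A_\perf$, with $A$ reduced and of finite type over $k$. By (R3), after replacing $A$ by some $A^{[r]}$, the tautological point of $Y(A_\perf)$ comes from a point $y\in Y(A)$. We will descend $y$ to a subring over which its tangent map at $x$ is injective.

Let $\hat A$ be the completion of $A$ at $x$, and let $\pi\colon\cO\to\hat A$ be the map defined by $y$. We first show that
\begin{equation}\label{eq-powers}
\hat A^{p^r}\subseteq\pi(\cO)\quad\text{for some }r.
\end{equation}
Let $C=\hat A\,\widehat\otimes_{\cO}\,\hat A$. The two pullbacks of $y$ to $C$ agree modulo all powers of the maximal ideal. By (R5) and (R4), the two maps $A\to C_\perf$ coincide. So there is a power $q$ of $p$ with $a^q\otimes1=1\otimes a^q$ in $C$ for all $a\in A$, and by continuity for all $a\in\hat A$. Mapping the second factor to $k$, we see that $\hat A/\fm_\cO\hat A$ is Artinian. Hence $\pi$ is finite and $C=\hat A\otimes_\cO\hat A$. The same identity now shows that $\pi$ is radicial. Thus $\pi(\cO)\subseteq\hat A$ is a finite universal homeomorphism, and so it is an isomorphism on perfections \cite[Lemma 3.8]{BS}. This proves \eqref{eq-powers}.

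Fix such an $r$. View $y$ as an element of $Y^{[r]}(A^{[-r]})$, and form
\[
S=Y_k\times_{Y^{[r]}}\Spec A^{[-r]}.
\]
By Step 2 this is an affine $k$-scheme of finite type. The point $y$ and the $p^r$-th power map $A^{[-r]}\to A$ define a morphism $\Spec A\to S$. Let $A'\subseteq A$ be the image of the coordinate ring of $S$. Then $A^{p^r}\subseteq A'$, and $y$ comes from a point $y'\in Y(A')$.

The completion $\hat A'$ at $x$ is a subring of $\hat A$ and a quotient of the completed local ring of $S$. Since $S$ is a subfunctor of $Y_k\times\Spec A^{[-r]}$, the ring $\hat A'$ is topologically generated by $\pi(\cO)$ and $\hat A^{p^r}$. By \eqref{eq-powers}, the map $\cO\to\hat A'$ is surjective. So the tangent map of $y'$ at $x$ is injective.

\emph{Step 4: the formal scheme.} Let $e\le d$ be the embedding dimension of $A'$ at $x$, and let $A''=A'\oplus(A')^{d-e}$ be the split square-zero extension. By (R1) we can lift $y'$ to a point $y''\in Y(A'')$ whose tangent map at $x$ is bijective. After shrinking $X$, we can embed $\Spec A''$ as a closed subscheme in a smooth affine $W$-scheme of relative dimension $d$. Let $M$ be the formal completion along this subscheme. By (R1), $y''$ extends to a morphism $M\to Y$. Its tangent map is bijective at $x$, and after shrinking again it is bijective everywhere.

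By construction $M\to Y$ is bijective on perfect rings. Let $R$ be semiperfect. Take \eqref{eq-cart} for $J=J_r(R)$ and pass to the colimit over $r$. Since both $M$ and $Y$ satisfy (R3), we get
\[
M(R)=M(R_\perf)\times_{Y(R_\perf)}Y(R)=Y(R).
\]
As $M$ and $Y$ are fpqc sheaves, $M\to Y$ is an isomorphism.
\end{proof}

\subsection{Representability in the smooth case}

\begin{prop}\label{prop-smooth}
If $G$ is smooth and $\delta=0$, then $Y=\RZ_{G,\mu,b}$ satisfies the hypotheses of Theorem \ref{thm-criterion}.
\end{prop}

\begin{proof}
By Proposition \ref{prop-inf}(a) the stack has no automorphisms, so $Y$ is an fpqc sheaf. By Lemma \ref{lem-etale} it is the \'etale sheafification of $\cP$.

The presheaf $\cP$ satisfies (R2) by Proposition \ref{prop-inf}(c) and (d). It satisfies (R3) by Proposition \ref{prop-perf}. The rings occurring in each of these conditions have the same affine \'etale site, and on this site sheafification commutes with filtered colimits of presheaves. So $Y$ satisfies (R2) and (R3).

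For (R1), note that $((1+e)U)\cdot h=(1+\Ad(\tau(h))^{-1}e)(U\cdot h)$. By Proposition \ref{prop-inf}(b), applied to split extensions, $\Ad(\tau(h))^{-1}$ therefore induces an isomorphism $Q_U\cong Q_{U\cdot h}$. These isomorphisms are transitive in $h$ and compatible with the bijections of that proposition. So the modules $Q_U$ descend to a module $\cT_y$ for every point $y$ of $Y$. By Proposition \ref{prop-inf}(b) and (d), the \'etale sheaf of lifts of $y\in Y(R/J)$ is a torsor under the quasi-coherent sheaf $\cT_y\otimes J$. It has a section because the base is affine.

Condition (R4) is Proposition \ref{prop-adlv}.

For (R5), the ring $C$ is strictly henselian, so the two points come from pairs $(U_1,g_1)$ and $(U_2,g_2)$ in $Z(C)$. Over $C/\fm_C^n$ they are related by a unique element of $H(C/\fm_C^n)$. These elements are compatible, and they define $h\in H(C)$ with $U_1\cdot h=U_2$. The elements $g_1\tau(h)$ and $g_2$ agree over $k$. By Lemma \ref{lem-rigid} they agree over $C_\perf$.
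\end{proof}

\subsection{Representability in the flat case}

\begin{prop}\label{prop-flat}
If $\delta=0$ and $(*)$ holds, then $\bRZ_{G^\sm,\mu,b}\to\bRZ_{G,\mu,b}$ is an isomorphism.
\end{prop}

\begin{proof}
We mark the objects attached to $G^\sm$ with a superscript. Proposition \ref{prop-inf} applies to both groups. In particular the two stacks are the fpqc sheaves associated with $\cP^\sm$ and $\cP$.

We first show that $Q^\sm_U\to Q_U$ is bijective for $(U,g)\in Z^\sm(R)$. We may assume that $R=\kappa$. Suppose that $\ind_U(\fg(G_i))$ is finite, as it is for $i=0$. By Corollary \ref{cor-index} for $G_i$, it equals $d$, and $\ind_U(\fn(G_i))=0$. By Lemma \ref{lem-dilate}(b) and (I1), the kernel of $\fg(G_{i+1})\to\fg(G_i)$ has index $0$. Hence $\ind_U(\fg(G_{i+1}))$ is finite, and so it also equals $d$. Then the cokernel has index $0$ as well. Thus each dilatation induces a bijection on the cokernels of the operators $P_U$, and the claim follows from Lemma \ref{lem-dilate}(c).

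By Proposition \ref{prop-inf}(b) and (d), we now have
\[
\cP^\sm(R)=\cP^\sm(R/J)\times_{\cP(R/J)}\cP(R)
\]
when $J^2=pJ=0$, and hence when $J$ is nilpotent. For small $J$, the map $\varinjlim\cP^\sm(R/J')\to\cP^\sm(R/J)$ is bijective and the corresponding map for $\cP$ is injective. So the formula holds for small $J$, and hence for $J=J_r(R)$.

Let $R$ be semiperfect, and pass to the colimit over $r$. By Proposition \ref{prop-perf}(a) we have $\varinjlim\cP^\sm(R^{[r]})=\varinjlim\cP(R^{[r]})$. Therefore $\cP^\sm(R)=\cP(R)$, and the associated sheaves agree.
\end{proof}

\subsection{Failure of descent}

\begin{prop}\label{prop-fail}
If $\delta\ne0$ or $(*)$ fails, then there is a faithfully flat map of reduced $k$-algebras $R\to R'$ such that $\RZ_{G,\mu,b}(R)\to\RZ_{G,\mu,b}(R')$ is not injective.
\end{prop}

\begin{proof}
The set $Z(k)$ contains $(b\mu^\sigma(p)^{-1},1)$. So in either case Corollary \ref{cor-index} gives a point $y=(U,g)\in Z(\kappa)$ with $\ind_U(\fg)=\infty$. Choose a nonzero vector $\xi\in\EE_\kappa^r$ with $P_U\xi=0$.

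For a $\kappa$-algebra $A$, the ideal $J=J_1(A)$ is small, and $W(J)$ is the kernel of $F$ on $W(A)$. For $a\in W(J)$ we have $\xi V(a)\in\fg[VW(J)]$. Put $h_a=1+\xi V(a)\in H(A)$. This element fixes $U$ by \eqref{eq-linear}, and it fixes $g$ by \eqref{eq-rigid}. The map $a\mapsto h_a$ is a homomorphism, functorial in $A$. It is injective, because some entry of $\xi$ is a unit times a power of $V$.

Let $R'=\kappa[w_0,w_1,\dots]$ and $R=\kappa[w_0^p,w_1^p,\dots]$, and let $w=(w_0,w_1,\dots)\in W(R')$. The difference $a$ of the two images of $w$ in $W(R'\otimes_RR')$ is a nonzero cocycle killed by $F$. Twisting the descent datum of $y_R$ by $h_a$, we obtain an object $y'$ of $\bRZ_{G,\mu,b}(R)$ which is isomorphic to $y$ over $R'$.

If $y'$ were isomorphic to $y_R$, then $h_a$ would be the coboundary of an automorphism of $y_{R'}$. But $R'$ embeds in $R'_\perf$, over which $H$ acts freely by Proposition \ref{prop-perf}(a). So $y_{R'}$ has no nontrivial automorphisms. This would force $h_a=1$, a contradiction.
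\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
Each of (i) and (iii) implies (ii). By Proposition \ref{prop-fail}, (ii) implies (iv). Assume (iv). Then (iii) holds by Proposition \ref{prop-inf}(a). Statement (i) and the remaining assertions follow from Propositions \ref{prop-flat} and \ref{prop-smooth} and Theorem \ref{thm-criterion}.
\end{proof}

\subsection{Remarks on special cases}\label{sub-examples}
If $G$ is reductive and $\nu$ is the Newton cocharacter of $b$, then the criterion reads
\[
\sum_\alpha(\langle\alpha,\mu\rangle-1)^+=\sum_\alpha(\langle\alpha,\nu\rangle-1)^+,
\]
where $\alpha$ runs through the absolute roots. In particular, for basic $b$ the functor is representable if and only if $\mu$ is minuscule.

\begin{ex}
Let $G=\GL_4$, and let $b$ be basic in the Levi subgroup $\GL_2\times\GL_2$. For $\mu=(3,2,1,0)$ and $\nu=(\frac52,\frac52,\frac12,\frac12)$ we get $\delta=0$ and $d=2$. For $\mu=(2,1,1,0)$ and $\nu=(\frac32,\frac32,\frac12,\frac12)$ we get $\delta=1$. So it is not enough for the datum to come from a minuscule datum for a Levi subgroup.
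\end{ex}

\begin{ex}
Let $G$ be split of type $E_8$, and let $\mu=\theta^\vee$ for a root $\theta$. Choose a root $\alpha$ with $\langle\alpha,\mu\rangle=1$, and let $b=\dot s_\alpha\mu(p)$, where $\dot s_\alpha\in G(\zz_p)$ represents the reflection. Then $\nu=(\mu+s_\alpha\mu)/2$. One root has value $2$ on $\mu$, and $56$ roots have value $1$. Two roots have value $\frac32$ on $\nu$, a further $27$ have value $1$, and the others have value less than $1$. Hence $\delta=0$, and $\RZ_{G,\mu,b}$ is a formally smooth formal scheme of relative dimension $57-29=28$.
\end{ex}

\begin{ex}
The subring $\zz_p[x_1,x_2,x_1^p/p,x_2^p/p]$ of $\mathbb Q_p[x_1,x_2]$ defines a flat non-smooth model $D$ of $\mathbb G_a^2$, on which $\GL_2$ acts. Let $G=D\rtimes\GL_2$ and $\mu(s)=\mathrm{diag}(1,s^{-1})$. The weights of $\Ad\circ\mu$ on $\Lie(G_K)$ lie in $\{-1,0,1\}$, so $\delta=0$ for every $b$. Here $\fn$ is the standard representation of $\GL_2$ modulo $p$. By Proposition \ref{prop-index}, condition $(*)$ holds if the image of $b$ in $\GL_2(K)$ has slopes $0,-1$, and it fails if the slopes are $-\frac12,-\frac12$. In the second case $\RZ_{G^\sm,\mu,b}$ is a formal scheme, while $\RZ_{G,\mu,b}$ is not a sheaf.
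\end{ex}

\begin{thebibliography}{SGA3}

\bibitem[BH]{BH} S. Bartling and M. Hoff, \emph{Moduli spaces of nilpotent displays}, arXiv:2404.10132.

\bibitem[BS]{BS} B. Bhatt and P. Scholze, \emph{Projectivity of the Witt vector affine Grassmannian}, Invent. Math. \textbf{209} (2017).

\bibitem[BLR]{BLR} S. Bosch, W. L\"utkebohmert and M. Raynaud, \emph{N\'eron models}, Springer, 1990.

\bibitem[BP]{BP} O. B\"ultel and G. Pappas, \emph{$(G,\mu)$-displays and Rapoport-Zink spaces}, J. Inst. Math. Jussieu \textbf{19} (2020); arXiv:1702.00291.

\bibitem[CGP]{CGP} B. Conrad, O. Gabber and G. Prasad, \emph{Pseudo-reductive groups}, 2nd ed., Cambridge University Press, 2015.

\bibitem[Da]{Da} P. Daniels, \emph{A Tannakian framework for $G$-displays and Rapoport-Zink spaces}, arXiv:1906.00899.

\bibitem[GR]{GR} O. Gabber and L. Ramero, \emph{Almost ring theory}, Lecture Notes in Math. 1800, Springer, 2003.

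\bibitem[GM]{GM} Z. Gardner and K. Madapusi, \emph{An algebraicity conjecture of Drinfeld and the moduli of $p$-divisible groups}, preprint, 2024.

\bibitem[HV1]{HV1} P. Hamacher and E. Viehmann, \emph{Irreducible components of minuscule affine Deligne-Lusztig varieties}, Algebra Number Theory \textbf{12} (2018).

\bibitem[HV2]{HV2} P. Hamacher and E. Viehmann, \emph{Finiteness properties of affine Deligne-Lusztig varieties}, Doc. Math. \textbf{25} (2020); arXiv:1902.07752.

\bibitem[Ka]{Ka} N. Katz, \emph{Slope filtration of $F$-crystals}, Ast\'erisque \textbf{63} (1979).

\bibitem[La]{La} E. Lau, \emph{Higher frames and $G$-displays}, Algebra Number Theory \textbf{15} (2021); arXiv:1809.09727.

\bibitem[PR]{PR} G. Pappas and M. Rapoport, \emph{Twisted loop groups and their affine flag varieties}, Adv. Math. \textbf{219} (2008).

\bibitem[RZ]{RZ} M. Rapoport and Th. Zink, \emph{Period spaces for $p$-divisible groups}, Ann. of Math. Studies 141, Princeton University Press, 1996.

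\bibitem[SGA3]{SGA3} M. Demazure and A. Grothendieck (eds.), \emph{Sch\'emas en groupes I}, Lecture Notes in Math. 151, Springer, 1970.

\bibitem[Wi]{Wi} G. Willis, \emph{The structure of totally disconnected, locally compact groups}, Math. Ann. \textbf{300} (1994).

\bibitem[Zh]{Zh} X. Zhu, \emph{Affine Grassmannians and the geometric Satake in mixed characteristic}, Ann. of Math. \textbf{185} (2017); arXiv:1407.8519.

\bibitem[Zi]{Zi} Th. Zink, \emph{The display of a formal $p$-divisible group}, Ast\'erisque \textbf{278} (2002).

\end{thebibliography}

\end{document}
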